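\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mot}{\mathcal M}
\newcommand{\oX}{\overline X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pardeg}{pardeg}

\begin{document}

\title[Families of $\GL_2$-type and half of the Arakelov bound]{Abelian schemes of $\GL_2$-type over a fixed curve and half of the Arakelov bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

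\begin{abstract}
Yang and Zuo constructed infinitely many abelian schemes of $\GL_2$-type over any four-punctured projective line. Their Hodge bundles reach exactly half of the Arakelov bound. We prove that one half is the threshold over every curve: up to finitely many eigen local systems, no family of $\GL_2$-type exceeds the fraction $\frac12+\varepsilon$. When the local eigenvalues have bounded order, one half is approached precisely over the finite \'etale covers of four-punctured lines. As consequences, we find all lines with at most six punctures over which the conclusion of Yang and Zuo holds, and we prove finiteness over every projective curve of genus three.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\oX$ be a smooth connected complex projective curve of genus $g$, with cotangent bundle $\Omega$ and tangent bundle $T$. Let $D=\{p_1,\dots,p_n\}$ be a finite subset, possibly empty, and put
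\[X=\oX\setminus D,\qquad \chi=2g-2+n.\]
We assume $\chi>0$. We write $\widetilde X$ for the universal cover of $X$ and $\gamma_i$ for a positive loop around $p_i$.

An abelian scheme $f\colon A\to X$ of relative dimension $h$ is \emph{of $\GL_2$-type} if the ring of integers of a number field of degree $h$ acts on it. The action gives a splitting
\[R^1f_*\C=\bigoplus_{j=1}^h\mathbb L_j\]
into eigen local systems of rank two. Their determinants have finite order, so twisting by characters of finite order turns them into representations $\rho\colon\pi_1(X)\to\SL_2(\C)$. If $f$ is not isotrivial, such a $\rho$ has Zariski dense image, and we call it \emph{motivic}. By \cite[\S9]{CS}, every Zariski dense $\SL_2$-local system of geometric origin is motivic in this sense.

Let $\Mot(X)$ be the set of conjugacy classes of motivic representations. Let $\Mot_N(X)$ be the subset where the eigenvalues of all $\rho(\gamma_i)$ are $N$-th roots of unity. Semistable families give elements of $\Mot_1(X)$. We always count families through these representations, so isogenies and extensions of the multiplication field produce nothing new.

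The Hodge bundle $E^{1,0}=f_*\Omega^1_{A/X}$ has a canonical parabolic extension to $\oX$. The Arakelov inequality \cite{Fa,De} says that the ratio
\[\kappa(\rho)=\frac{2\pardeg E^{1,0}}{h\,\chi}\]
is at most $1$. This ratio depends only on $\rho$, and the value $1$ characterizes certain Shimura curves \cite{VZ}. Our starting point is the following existence theorem.

\begin{theorem}[Yang--Zuo \cite{YZ1,YZ2}, Lam--Litt \cite{LL}]\label{thm:YZ}
Let $X=\PP^1\setminus\{0,1,\lambda,\infty\}$, with $\lambda\in\C\setminus\{0,1\}$. Infinitely many $\rho\in\Mot(X)$ have nontrivial unipotent monodromy at $0,1,\lambda$, and the negative of a nontrivial unipotent at $\infty$.
\end{theorem}

The eigen Higgs bundles of these families are all of the form $\mathcal O\oplus\mathcal O(-1)$, with parabolic weight $\frac12$ at $\infty$. Hence $\kappa=\frac12$ for each of them.

Yang and Zuo ask what happens for more punctures \cite{YZ2}, and Lam and Litt ask about projective curves \cite{LL}. Deligne's finiteness theorem \cite{De} does not answer this, because the coefficient field is not fixed. Lam \cite{Lam} proved finiteness for projective curves of genus two and for four unipotent punctures, and he expects it for all projective curves. In his two cases there are only finitely many non-unitary variations of Hodge structure to begin with. For a line with \emph{generic} punctures, the question is settled by the classification of finite mapping class group orbits \cite{LT,LLL,BM}. That classification does not bound the motivic representations over a given configuration of algebraic points.

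Our main result applies to every curve. It shows that the families in Theorem~\ref{thm:YZ} are extremal, and it identifies the curves over which the extreme value is reached.

\begin{theorem}\label{thm:main}
Let $X$ be any curve as above, and let $\varepsilon>0$.
\begin{enumerate}
\item Only finitely many $\rho\in\Mot(X)$ satisfy $\kappa(\rho)>\frac12+\varepsilon$.
\item If $X$ is not a finite \'etale cover of a four-punctured projective line, then for each $N$ only finitely many $\rho\in\Mot_N(X)$ satisfy $\kappa(\rho)>\frac12-\frac1{2\chi}+\varepsilon$.
\item If $X$ is such a cover, then infinitely many $\rho\in\Mot_2(X)$ satisfy $\kappa(\rho)=\frac12$.
\end{enumerate}
\end{theorem}

Part (3) follows from Theorem~\ref{thm:YZ} by pullback, so the content lies in (1) and (2). Part (1) has no hypothesis on the local monodromy. Its $\varepsilon$ cannot be dropped, since the triangle group of signature $(p,\infty,\infty)$ has $\kappa=\frac12+\frac1{2p}$ for each odd prime $p$. The constant in (2) is also attained. Indeed, pull back Theorem~\ref{thm:YZ} along a double cover branched over one puncture and one other point. The result is a seven-punctured line, with $\chi=5$ and $\kappa=\frac25$.

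For small $\chi$ the proof gives complete answers, with no condition on $\kappa$.

\begin{corollary}\label{cor:six}
Let $X=\PP^1\setminus D$ with $3\le n\le6$. The following are equivalent.
\begin{enumerate}
\item For some $N$, infinitely many $\rho\in\Mot_N(X)$ are non-scalar at every puncture.
\item Either $n=4$, or $n=6$ and $D$ is projectively equivalent to a set $\{0,\infty,\pm1,\pm a\}$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:ss}
Suppose $\chi\le4$. Then $\Mot_1(X)$ is infinite if and only if $X$ is an \'etale double cover of a four-punctured projective line. In particular, $\Mot(X)$ is finite for every projective curve $X$ of genus three.
\end{corollary}

We do not decide Lam's expectation in genus four or more, and our finiteness statements are not effective.

The number $\frac12$ comes from a theorem on degenerating local systems that involves no arithmetic. A \emph{logarithm} of $\rho$ is a tuple of matrices $R=(R_i)$ with $\exp(2\pi\sqrt{-1}R_i)=\rho(\gamma_i)$, where $R_i$ is scalar whenever $\rho(\gamma_i)$ is. It determines a bundle $E(\rho,R)$ on $\oX$ with a logarithmic connection $\nabla$. Sections over $X$ are equivariant holomorphic maps $v\colon\widetilde X\to\C^2$. At $p_i$ we require $z^{-R_i}v$ to be holomorphic, where $z$ is a local coordinate. For a line subsheaf $L$ of a rank two bundle $E$, put
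\[b(L)=\chi+\deg E-2\deg L.\]
If $\rho$ is irreducible and $L\subset E=E(\rho,R)$ is a subbundle, then $b(L)$ is the number of zeros of the Kodaira--Spencer map $\theta\colon L\to(E/L)\otimes\Omega(D)$ induced by $\nabla$.

\begin{theorem}\label{thm:deg}
Let $\rho_t\colon\pi_1(X)\to\SL_2(\C)$, for $0<|t|<t_0$, be a holomorphic family of irreducible representations. Assume that the matrix entries are meromorphic at $t=0$, and that some trace has a pole there. Let $R(t)$ be a holomorphic family of logarithms whose eigenvalues extend holomorphically to $t=0$. Suppose that, for a fixed integer $b<\chi$, every $E_t=E(\rho_t,R(t))$ has a line subsheaf $L$ with $b(L)=b$. Then
\[2b\ge\chi.\]
If equality holds, then $X$ is a finite \'etale cover of a four-punctured projective line.
\end{theorem}

\section{\bf Discussion on Theorem \ref{thm:deg}}

The idea is that, near $t=0$, moving $t$ acts on the bundle $E_t$ like a linear flow on a Hitchin fibre. A very unstable bundle cannot stay that unstable along this flow. The proof has five steps:
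\begin{itemize}
\item rescale the connections so that they converge to a Higgs field that is not nilpotent;
\item use the growth of flat sections to cut $\oX$ into two parts, on each of which $\rho_t$ extends to $t=0$;
\item show that changing $t$ amounts, in the limit, to regluing the bundle along the cut;
\item compare the maximal subbundles at two times to get a nonzero vector field;
\item analyze the case in which this vector field has as few poles as possible.
\end{itemize}
The first step is Simpson's compactification of the de Rham moduli space \cite{Si2}. The second uses the link between WKB asymptotics and actions on trees, as developed by Dumas \cite{Du} and Katzarkov--Noll--Pandit--Simpson \cite{KNPS}. The cut is the dual curve system of Culler--Shalen \cite{CuS}. We prove what we need from this circle of ideas directly.

\subsection{\bf Passing to a limit Higgs bundle.}

\begin{lemma}\label{lem:limit}
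There are sequences $t_k\to0$ and $\hbar_k\to0^+$, and a semistable Higgs bundle $(E,\Phi)$ with $\Phi\colon E\to E\otimes\Omega(D)$, having the following properties.
\begin{enumerate}
\item In suitable frames on a fixed finite cover of $\oX$, the transition matrices of $E_{t_k}$ converge to those of $E$. Flat sections satisfy $\hbar_k\,dv=A_kv$, where $A_k\to\Phi$.
\item We have $\tr\Phi=0$ and $\Phi^2=q\cdot\mathrm{id}$, with $0\neq q\in H^0(\oX,\Omega^{\otimes2}(D))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be the quasi-projective moduli space of semistable logarithmic $\hbar$-connections of rank two and degree $\deg E_t$, where $\hbar$ ranges over $\C$ \cite[Theorem 4.7]{Si1}. The group $\C^*$ acts on $M$ by scaling. The nilpotent Higgs bundles form a compact subset $\mathcal N$ of the fibre $\hbar=0$, because the Hitchin map is proper \cite{Ni}. Fix a compact neighborhood $W$ of $\mathcal N$ in $M$.

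Take any sequence $t_k\to0$, and let $m_k\in M$ be the stable point $(E_{t_k},\nabla)$. These points leave every compact set, since some trace is unbounded. Let $L\subset E_{t_k}$ be the saturation of the given subsheaf. As $\hbar\to0$, the point $\hbar m_k$ tends to $(L\oplus E_{t_k}/L,\theta)$. This Higgs bundle is stable, because $\theta\ne0$ and $2\deg L>\deg E_{t_k}$, and it lies in $\mathcal N$. So for large $k$ there is $\hbar_k\in(0,1)$ with $\hbar_km_k\in\partial W$.

Pass to a subsequence along which $\hbar_k$ and $\hbar_km_k$ converge. Then $\hbar_k\to0$, as otherwise $m_k$ would converge. The limit lies in $\partial W$, so it is a Higgs bundle that is not nilpotent.

The space $M$ is a GIT quotient of a parameter scheme carrying a universal family. Each compact subset of such a quotient lies in the image of a compact set \cite{Sc}. So a subsequence has converging representatives. This gives (1), after a change of sign of $\Phi$.

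The determinant connection does not depend on $t$, so $\tr\Phi=0$, and therefore $q\ne0$. The eigenvalues of $R(t_k)$ are bounded, so the residues of $\Phi$ are nilpotent. Hence $q$ has at most simple poles.
\end{proof}

Let $C\to\oX$ be the normalized double cover $\omega^2=q$, which may be disconnected, and let $\iota$ be its involution. The form $\omega$ is holomorphic on $C$, and $\iota^*\omega=-\omega$. Let $X^\circ\subset X$ be the complement of the zeros of $q$. For a local branch of $\omega$ on $X^\circ$, let $\ell_\pm$ be the eigenline of $\Phi$ with eigenvalue $\pm\omega$.

\subsection{\bf Cutting the curve by the growth of flat sections.}

Let $\mathfrak o=\C\{t\}$, let $\mathcal K$ be its fraction field, and put $\sigma_k=\log(1/|t_k|)$. Choose Hermitian metrics on the $E_{t_k}$ converging smoothly to a metric on $E$. Over $X$, multiply them by positive functions so that the flat volume forms have length one. Identify $\C^2$ with the space of flat sections on $\widetilde X$. Evaluation at $x\in\widetilde X$ then gives a unimodular norm $\|\cdot\|_{x,k}$ on $\C^2$.

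\begin{lemma}\label{lem:wkb}
After rescaling $\Phi$ and passing to a subsequence, the following holds near every point of $\widetilde X$ above $X^\circ$, for either branch of $\omega$. There are a basis $e_+,e_-$ of $\mathcal K^2$ of determinant one and a function $w$ with $dw=\operatorname{Re}\omega$ such that, uniformly in $x$, the line spanned by $e_\pm(t_k)$ at $x$ tends to $\ell_\pm(x)$, and
\[\|e_\pm(t_k)\|_{x,k}=|t_k|^{\mp w(x)+o(1)}.\]
\end{lemma}

\begin{proof}
Call a smooth loop $c$ in $C$, lying above $X^\circ$, \emph{positive} if $\operatorname{Re}\omega(c')>0$ throughout. The flow of the vector field $1/\omega$ is defined almost everywhere and preserves a finite area. By Poincar\'e recurrence, some orbit leaves a small disc around the given point $x_0$ and later returns, passing very close to $x_0$ both times. Close it up inside the disc. In this way we get, for all $x$ near $x_0$, homotopic positive loops through $x$ that form a compact family.

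Along a positive loop, write a flat section as $(v_+,v_-)$ in an eigenframe of $\Phi$. The ratio $\zeta=v_-/v_+$ satisfies
\[\hbar_k\zeta'=-2\omega(c')\zeta+o(1)(1+|\zeta|^2).\]
For each $\epsilon>0$ and all large $k$, the disc $|\zeta|\le\epsilon$ is therefore preserved along the loop. So the monodromy has an eigenvector whose line stays within $o(1)$ of $\ell_+$. Its eigenvalue has modulus
\[\exp\Big(\hbar_k^{-1}\Big(\int_c\operatorname{Re}\omega+o(1)\Big)\Big).\]
Reversing the loop shows that the other eigenline stays within $o(1)$ of $\ell_-$.

It follows that $\tr\rho_t(c)$ has a pole at $t=0$, and that $\hbar_k\sigma_k$ has a finite positive limit. Rescale so that $\hbar_k=1/\sigma_k$. Since its trace has a pole, $\rho_t(c)$ is diagonalizable over $\mathcal K$. Let $e_+,e_-$ be the eigenvectors, normalized to have determinant one. Their lines converge as claimed. Consequently the functions $w_k(x)=\sigma_k^{-1}\log\|e_+(t_k)\|_{x,k}$ satisfy $dw_k\to\operatorname{Re}\omega$, and
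\[\log\|e_-(t_k)\|_{x,k}=-\sigma_kw_k(x)+O(1).\]

It remains to bound $w_k(x_0)$. By the differential equation, each fixed $\rho_{t_k}(\gamma)$ has operator norm $e^{O(\sigma_k)}$ for $\|\cdot\|_{x_0,k}$. By irreducibility, finitely many $\rho_t(\gamma)$ span the matrix algebra over $\mathcal K$. So the four matrix units also have operator norm $e^{O(\sigma_k)}$. Hence the unimodular norm $\|\cdot\|_{x_0,k}$ is within a factor $e^{O(\sigma_k)}$ of the standard norm, and $w_k(x_0)$ is bounded. A diagonal argument over countably many neighborhoods finishes the proof.
\end{proof}

For $v=a_+e_++a_-e_-\in\mathcal K^2$, the lemma gives
\begin{equation}\label{eq:N}
N_x(v):=\lim_k\sigma_k^{-1}\log\|v(t_k)\|_{x,k}=\max\big(w(x)-\ord_t a_+,\ -w(x)-\ord_t a_-\big).
\end{equation}
The left side is independent of the local choices and is equivariant under $\pi_1(X)$. Its values on nonzero vectors form the set $\pm w(x)+\Z$, and the condition $dw=\operatorname{Re}\omega$ fixes the sign. Thus $w$ modulo $\Z$ is well defined on the part of $C$ above $X^\circ$. Since $\omega$ is holomorphic, it extends to a map
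\[w\colon C\to\R/\Z,\qquad dw=\operatorname{Re}\omega,\qquad w\circ\iota=-w.\]
This map is open, hence surjective. Put $\bar w=\operatorname{dist}(w,\Z)$, a continuous function from $\oX$ onto $[0,\frac12]$.

Choose an interval $[r-\epsilon,r+\epsilon]\subset(0,\frac12)$ that avoids the finitely many values of $\bar w$ on $\oX\setminus X^\circ$. Set
\[U_0=\{\bar w<r+\epsilon\},\qquad U_1=\{\bar w>r-\epsilon\},\qquad\delta=\{\bar w=r\},\]
and orient $\delta$ as the boundary of $\{\bar w\le r\}$. On $U_0\cap U_1$ we always use the branch of $\omega$ with $d\bar w=\operatorname{Re}\omega$. The integral of $\omega$ over $\delta$ is $\sqrt{-1}$ times the flat length of $\delta$, so
\begin{equation}\label{eq:nonzero}
\int_\delta\omega\ne0.
\end{equation}
The chosen branch identifies $\delta$ with the fibre $w^{-1}(r)\subset C$. Hence every holomorphic one-form $\alpha$ on $C$ satisfies
\begin{equation}\label{eq:dual}
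\int_\delta\alpha=\int_Cdw\wedge\alpha=\frac12\int_C\bar\omega\wedge\alpha.
\end{equation}

\subsection{\bf Changing the parameter by regluing the bundle.}

For $u\in\C$, let $E^u$ be the bundle whose sections are pairs $(v_0,v_1)$ of sections of $E$ over $U_0$ and $U_1$ with
\begin{equation}\label{eq:glue}
v_0=\exp(u\Phi/\omega)\,v_1\quad\text{on }U_0\cap U_1.
\end{equation}
The gluing commutes with $\Phi$, so $\Phi$ is also a Higgs field on $E^u$. On a $\Phi$-invariant line subbundle the gluing acts by locally constant scalars, which does not change the degree. Therefore $(E^u,\Phi)$ is semistable.

\begin{proposition}\label{prop:reglue}
Every $E^u$ has a line subsheaf $L$ with $b(L)=b$.
\end{proposition}

\begin{proof}
Consider the $\mathfrak o$-lattices
\[\Lambda_0=\{N_x<\tfrac12\}\ \text{ over }U_0\cap X^\circ,\qquad\Lambda_1=\{N_x<0\}\ \text{ over }U_1\cap X^\circ.\]
By \eqref{eq:N} they are locally constant. They are equivariant, and they extend across the zeros of $q$ in $X$. In bases of $\Lambda_j$, the restriction of $\rho_t$ to $U_j\cap X$ is a holomorphic family of local systems over a full disc around $t=0$.

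The corresponding family of bundles extends over the punctures, in agreement with $E_t$ for $t\neq0$. To see this at $p_i$, choose a logarithm of the local monodromy that is holomorphic at $t=0$ in a basis of $\Lambda_j$. It defines an extension $E'_t$ for all small $t$. For $t\ne0$ we have $z^cE'_t\subset E_t\subset z^{-c}E'_t$ with $c$ fixed, since $E_t$ arises from $E'_t$ by multiplying generalized eigenspaces by fixed powers of $z$. These eigenspaces are meromorphic in $t$. The resulting map to a Grassmannian extends to $t=0$, and this gives the required extension.

We now have a vector bundle on the product of $U_j$ and a disc. Its base is Stein and has the homotopy type of a graph, so the bundle is holomorphically trivial by Grauert's theorem. Put $t'=e^{2u}t$. A trivialization gives isomorphisms
\[g_j\colon E_t|_{U_j}\to E_{t'}|_{U_j}.\]
In the flat frames defined by a basis of $\Lambda_j$, we have $g_j=1+O(t)$, locally uniformly on $U_j\cap X$. Thus $E_{t'}$ is obtained from $E_t$ by regluing with $G=g_0^{-1}g_1$.

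Locally on $U_0\cap U_1$, multiply $e_\pm$ by opposite powers of $t$ so that $w=\bar w\in(0,\frac12)$. Then $\Lambda_0$ has basis $e_+,e_-$, and $\Lambda_1$ has basis $te_+,e_-$. In the basis $e_+(t),e_-(t)$ we get
\[G=(1+O(t))\begin{pmatrix}t'&0\\0&1\end{pmatrix}(1+O(t))\begin{pmatrix}t^{-1}&0\\0&1\end{pmatrix}
=\begin{pmatrix}e^{2u}+O(t)&O(t)\\O(1)&1+O(t)\end{pmatrix}.\]
Take $t=t_k$ and scale $e_\pm$ to unit length. By Lemma~\ref{lem:wkb}, the two off-diagonal entries become
\[O\big(|t_k|^{1-2w+o(1)}\big)\quad\text{and}\quad O\big(|t_k|^{2w+o(1)}\big).\]
Both tend to zero, and the two lines tend to $\ell_\pm$. So $G$ converges to $e^u\exp(u\Phi/\omega)$ in the frames of Lemma~\ref{lem:limit}. The scalar $e^u$ can be absorbed on $U_1$.

Hence the transition matrices of $E_{e^{2u}t_k}$ converge to those of $E^u$. The given line subsheaves have constant degree, so their classes subconverge in the Picard variety. After normalization, their inclusions subconverge to a nonzero map by Montel's theorem.
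\end{proof}

\subsection{\bf The inequality.}

Since $b<\chi$, the bundle $E^u$ is unstable, and it has a unique line subbundle $L_u$ of maximal degree. Restrict $u$ to a small disc on which $L_u$ has constant degree and varies holomorphically. Put $b'=b(L_u)\le b$. By semistability, the map $L_u\to(E^u/L_u)\otimes\Omega(D)$ induced by $\Phi$ is nonzero. Its divisor $B_u$ has degree $b'$.

Over $U_j$ we may view $L_u$ as a moving line in the fixed bundle $E$. Let $v$ be a local generator, and let a dot denote $\partial/\partial u$. Define
\[\xi_j(u)=\frac{v\wedge\dot v}{v\wedge\Phi v}\in H^0\big(U_j,T(-D+B_u)\big).\]
This does not depend on the generator. Differentiating \eqref{eq:glue} gives
\begin{equation}\label{eq:jump}
\xi_0(u)-\xi_1(u)=1/\omega\quad\text{on }U_0\cap U_1.
\end{equation}

For local computations, trivialize $E$ and $\Omega(D)$ so that $v=(1,s)$ and $\Phi=\left(\begin{smallmatrix}x_1&x_2\\x_3&-x_1\end{smallmatrix}\right)$. Put
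\[\theta=v\wedge\Phi v=x_3-2x_1s-x_2s^2,\qquad a=x_1+x_2s.\]
Then $\xi_j=\dot s/\theta$, and
\begin{equation}\label{eq:local}
\dot\theta=-2a\dot s,\qquad q=a^2+x_2\theta,\qquad\xi_j\,q=\dot a-\frac{\dot\theta}{2\theta}\,a.
\end{equation}

\begin{lemma}
The pair $\xi(u)=(\xi_0(u),\xi_1(u))$ is not constant in $u$.
\end{lemma}

\begin{proof}
Suppose it is constant. We show that the one-form $\xi_jq$ is holomorphic at each point $p\in U_j$. As $\xi_j$ does not depend on $u$, we may choose $u$ so that $\ord_p\theta$ takes its generic value. Then $\dot\theta/\theta$ is holomorphic at $p$. By \eqref{eq:local}, $\xi_jq$ is a holomorphic section of $\Omega(D)$ near $p$. This settles the case $p\notin D$.

Let $p\in D$, so that $q(p)=0$ in the logarithmic frame. If $\theta(p)\ne0$, then $\xi_j$ is holomorphic in that frame, and $\xi_jq$ has no residue. Otherwise $\theta(p)=0$ for all $u$. Then $a(p)=0$ for all $u$ by the second formula in \eqref{eq:local}, and the third formula again shows that there is no residue.

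Stokes' theorem on the two sides of $\delta$ now gives $\int_\delta\xi_0q=\int_\delta\xi_1q=0$. By \eqref{eq:jump} this means $\int_\delta\omega=0$, contradicting \eqref{eq:nonzero}.
\end{proof}

Shrink the disc so that $\xi(u)\ne\xi(u')$ whenever $u\ne u'$. The right side of \eqref{eq:jump} does not depend on $u$. So the differences on $U_0$ and $U_1$ glue to a section
\begin{equation}\label{eq:diff}
0\ne\xi(u)-\xi(u')\in H^0\big(\oX,T(-D+B_u+B_{u'})\big).
\end{equation}
This line bundle has degree $2b'-\chi$. Hence $2b\ge2b'\ge\chi$.

\subsection{\bf The case of equality.}

Suppose $2b=\chi$. Then $b'=b$, and the section \eqref{eq:diff} vanishes nowhere. As a meromorphic section of $T(-D)$, its polar divisor is thus exactly $B_u+B_{u'}$. That divisor is also at most $\max(B_u,B_{u'})$, so $B_u$ and $B_{u'}$ are disjoint. Moreover $\mathcal O(B_u+B_{u'})\simeq\Omega(D)$ for all $u\neq u'$. Hence all the $B_u$ are divisors of sections $s_u$ of a single square root of $\Omega(D)$.

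The section \eqref{eq:diff} is a nonzero constant multiple of $1/(s_us_{u'})$. Summing cyclically over three values of $u$ gives a linear relation among the three sections. So the $s_u$ lie in a pencil without base points. We obtain a map $\pi\colon\oX\to\PP^1$ of degree $b$ such that $B_u=\pi^*(y(u))$, with $y$ nonconstant. Let $\eta$ be a meromorphic vector field with
\begin{equation}\label{eq:eta}
\operatorname{div}\eta=D-2\pi^*(\infty).
\end{equation}

For general $u$, the divisor $B_u$ consists of distinct points $z_1,\dots,z_b\in X^\circ$. Near $z_i$, the function $\theta$ is $\pi-y$ times a unit, and $a(z_i)^2=q(z_i)\neq0$. By \eqref{eq:local},
\begin{equation}\label{eq:pole}
\xi=\frac{\dot y}{2a\,(\pi-y)}+O(1),\qquad\dot\xi=\frac{\dot y^2}{2a\,(\pi-y)^2}+O\Big(\frac1{\pi-y}\Big).
\end{equation}
On the other hand, $\dot\xi$ is a global section of the trivial bundle $T(-D+2B_u)$. So it is a constant multiple of $\eta/(\pi-y)^2$. Comparison shows that $a(z_i)\eta(z_i)$ does not depend on $i$. In particular the function $q\eta^2$ is constant on the fibres of $\pi$. By \eqref{eq:eta},
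\[q\eta^2=P(\pi)\]
for a nonzero polynomial $P$ of degree at most $4$.

Let $C_0$ be the normalized double cover $Y^2=P(y)$ of $\PP^1$, and let $\varpi=(\pi,\omega\eta)\colon C\to C_0$. The points $\tilde z_i\in C$ above $z_i$ at which $\omega=a(z_i)$ form one fibre of $\varpi$. Put
\[\omega_0=b^{-1}\operatorname{Tr}_\varpi\omega,\qquad\alpha=\omega-\varpi^*\omega_0.\]
The form $\alpha$ is holomorphic and anti-invariant under $\iota$, and $\operatorname{Tr}_\varpi\alpha=0$. The product $\omega\alpha$ descends to an element of $H^0(\oX,\Omega^{\otimes2}(D))$. Apply the residue theorem to $\xi_j\,\omega\alpha$ on the two sides of $\delta$. By \eqref{eq:jump} and \eqref{eq:pole}, the integral $\int_\delta\alpha$ is a constant multiple of
\[\sum_i\frac{\alpha}{d\pi}(\tilde z_i)=\frac{\operatorname{Tr}_\varpi\alpha}{dy}=0.\]
Then \eqref{eq:dual} gives $0=\int_C\bar\omega\wedge\alpha=\int_C\bar\alpha\wedge\alpha$, so $\alpha=0$.

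Thus $\omega_0$ is a nonzero holomorphic form on $C_0$. Since $\deg P\le4$, the curve $C_0$ has genus one and is branched over a set $D_0$ of four points. Also $\omega_0=c\,dy/Y$ for a constant $c\ne0$. The identity $\omega=\varpi^*\omega_0$ now reads $\eta=P(\pi)/(c\,d\pi)$. Taking divisors and using \eqref{eq:eta}, we find that the ramification divisor of $\pi$ is $\pi^*D_0-D$. Hence $D=\pi^{-1}(D_0)$ as sets, and $\pi$ is unramified on $X$. This completes the proof of Theorem~\ref{thm:deg}.\qed

\section{\bf The proof of Theorem \ref{thm:main} and its corollaries}

We pass from an infinite set of motivic representations to its Zariski closure, and we apply Theorem~\ref{thm:deg} at an end of that closure.

\subsection{\bf The Hodge line bundle.}

Suppose the eigenvalues of $R$ are real, and let $L\subset E(\rho,R)$ be a line subbundle. In a flat frame on a sector at $p_i$, a generator of $L$ has size $|z|^{c_i+o(1)}$ for some $c_i$. The parabolic degree $\pardeg L=\deg L+\sum c_i$ does not depend on $R$. Let $\beta_i$ be the difference of the eigenvalues of $R_i$. If $L$ is not an eigenline of the residue at any $p_i$ with $\beta_i\ne0$, then $c_i$ is the smaller eigenvalue. Since $\deg E(\rho,R)=-\sum\tr R_i$, in that case
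\begin{equation}\label{eq:pardeg}
2\pardeg L=\chi-b(L)-\sum_i|\beta_i|.
\end{equation}
Taking a wedge product shows that at most one line subbundle has positive parabolic degree. For unitary $\rho$ there is none.

Let $\mathcal H$ be the set of irreducible characters that underlie polarized complex variations of Hodge structure. Such a $\rho$ is either unitary, or conjugate into $\SL_2(\R)$ with a nonconstant equivariant holomorphic period map $\varphi$ from $\widetilde X$ to the upper half-plane. In the second case, Schwarz's lemma gives two possible local forms at $p_i$:
\begin{itemize}
\item $\rho(\gamma_i)$ is elliptic or scalar, and in a suitable disc coordinate $\varphi$ is $z^\beta$ times a unit, with $\beta>0$;
\item $\rho(\gamma_i)$ is parabolic, and in a suitable half-plane coordinate $\varphi$ is $(2\pi\sqrt{-1})^{-1}\log z$ plus a holomorphic function.
\end{itemize}
Call $R$ \emph{adapted} if, at each elliptic puncture, it equals $\operatorname{diag}(c+\beta,c)$ in the basis belonging to the disc coordinate. The Hodge line spanned by $(\varphi,1)$ then extends to a subbundle $L_\rho\subset E(\rho,R)$ to which \eqref{eq:pardeg} applies. Put
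\[b(\rho)=b(L_\rho),\qquad e(\rho)=2\pardeg L_\rho.\]
By Gauss--Bonnet, $2\pi e(\rho)$ is the area of $X$ for the pullback of the Poincar\'e metric by $\varphi$. So $0<e(\rho)\le\chi-b(\rho)$. For unitary $\rho$, put $e(\rho)=0$.

By Schwarz's lemma, period maps do not increase the Poincar\'e metric of $X$. Hence $\mathcal H$ is bounded in the character variety. By Montel's theorem it is closed in the irreducible locus, and by dominated convergence $e$ is continuous on it.

A motivic $\rho$ has algebraic integer traces, and its local eigenvalues are roots of unity. All its Galois conjugates lie in $\mathcal H$, and at least one is non-unitary. Decomposing $E^{1,0}$ into eigenbundles gives
\begin{equation}\label{eq:kappa}
\kappa(\rho)=\frac1\chi\cdot\big(\text{the average of $e$ over the Galois conjugates of }\rho\big).
\end{equation}

\subsection{\bf The limit of the Galois orbits.}

Let $\rho_k$ be a sequence of distinct elements of $\Mot(X)$. Choose an eigenvalue $\alpha_{k,i}$ of each $\rho_k(\gamma_i)$. We regard $P_k=(\rho_k,\alpha_k)$ as a point of an affine space over $\Q$. Its coordinates are the $\alpha_i^{\pm1}$ and finitely many traces that generate the trace ring over $\Z$. They are algebraic integers, and all conjugates of all the $P_k$ lie in one compact set.

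After passing to a subsequence, the $P_k$ lie in a $\Q$-irreducible variety $Z$ of dimension $m\ge1$, and each proper closed $\Q$-subvariety contains only finitely many of them. We may also assume that the uniform probability measures on their Galois orbits converge weakly to a measure $\nu$ on $Z(\C)$.

Let $F$ be a polynomial with integer coefficients that is not identically zero on $Z$. For large $k$, the value $F(P_k)$ is a nonzero algebraic integer. Taking norms and using upper semicontinuity, we get
\begin{equation}\label{eq:norm}
\int\log|F|\,d\nu\ge0.
\end{equation}
The next lemma uses an auxiliary polynomial, in the manner of Fekete and Bombieri--Pila \cite{BP}.

\begin{lemma}\label{lem:null}
Every locally closed complex analytic subset of $Z(\C)$ of dimension less than $m$ has $\nu$-measure zero.
\end{lemma}

\begin{proof}
Such a set is covered by countably many sets $S=j(\Delta)$. Here $\Delta\subset\C^{m-1}$ is the closed unit polydisc, and $j$ is holomorphic near $2\Delta$. Choose $m$ coordinates that are algebraically independent on $Z$. Consider polynomials in them of degree less than $d$ in each variable, with coefficients in $\{0,1,\dots,2^d\}$. There are more than $2^{d^{m+1}}$ of these. They and their differences are bounded by $e^{cd}$ on $j(2\Delta)$ and on the support of $\nu$, for a constant $c$.

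Fix a positive integer $A$. Compose each polynomial with $j$, and record to precision $2^{-Ad}$ the Taylor coefficients whose exponents are all less than $Ad$. There are only $\exp(O_A(d^m))$ possible records. For large $d$, two polynomials have the same record. By Cauchy's estimates, their difference $F$ satisfies $|F|\le e^{2cd}2^{-Ad}$ on $S$. Now \eqref{eq:norm} gives $\nu(S)A\log2\le2c$. Since $A$ is arbitrary, $\nu(S)=0$.
\end{proof}

Let $Z^\circ\subset Z(\C)$ be the dense Zariski open set of smooth points at which $\rho$ is irreducible and each $\rho(\gamma_i)$ has its generic Jordan type. By Lemma~\ref{lem:null} it has full measure. Hence $\nu$-almost every point lies over $\mathcal H$, and \eqref{eq:kappa} gives
\begin{equation}\label{eq:limit}
\lim_k\kappa(\rho_k)=\frac1\chi\int e\,d\nu.
\end{equation}
Locally on $Z^\circ$, the characters come from a holomorphic family of representations, and a logarithm at one point extends uniquely to nearby points.

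\begin{lemma}\label{lem:persist}
For $\nu$-almost every non-unitary point $P=(\rho,\alpha)$, the following holds. If an adapted logarithm at $P$ is extended to nearby points of $Z^\circ$, then each resulting bundle has a line subsheaf $L$ with $b(L)=b(\rho)$.
\end{lemma}

\begin{proof}
Cover $Z^\circ$ by countably many polydiscs carrying such families. Each family has countably many logarithms. For a given logarithm and a given degree, the locus where a line subsheaf of that degree exists is closed analytic. This follows from semicontinuity of $h^0$ and compactness of the Picard variety. By Lemma~\ref{lem:null}, the union of those loci that are proper subsets has measure zero.
\end{proof}

\subsection{\bf Bounding the limit.}

We distinguish two cases according to the projection $\alpha\colon Z\to\Gm^n$.

\medskip
{\bf Case 1.} \emph{The projection is not a finite morphism.} This always happens if all $\rho_k$ lie in one set $\Mot_N(X)$.

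Let $P=(\rho,\alpha)$ be a point as in Lemma~\ref{lem:persist}. The geometric components of $Z$ are Galois conjugate, so the one containing $P$ is not proper over $\Gm^n$. Compactify it relative to $\Gm^n$, and join $P$ to a boundary point by an irreducible curve. On a finite cover of the normalized curve, the characters come from a representation over the function field.

Take a local parameter $t$ at a point above the boundary point. Some trace has a pole at $t=0$, while the $\alpha_i$ are holomorphic and nonzero there. Continue the adapted logarithm along a path from a point near $P$ to the punctured $t$-disc, avoiding finitely many bad points. Its eigenvalues are holomorphic on the whole disc. The existence of a subsheaf with $b(L)=b(\rho)$ is a closed analytic condition that holds near the start of the path. By the identity theorem it holds on the punctured disc. Theorem~\ref{thm:deg} now shows that, for almost every non-unitary point,
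\begin{equation}\label{eq:key}
\begin{gathered}
2b(\rho)\ge\chi,\\
\text{with equality only if $X$ is a finite \'etale cover of a four-punctured line.}
\end{gathered}
\end{equation}
Thus $e\le\chi/2$ almost everywhere. If $X$ is not such a cover, then $e\le(\chi-1)/2$ almost everywhere.

\medskip
{\bf Case 2.} \emph{The projection is finite.} Here $e$ may exceed $\chi/2$ on a set of positive measure, and we bound its mean.

The image of $Z$ is closed and has a Zariski dense set of torsion points. By Laurent's theorem \cite{La}, it is a finite union of torsion translates of an $m$-dimensional subtorus. After renumbering, $\psi=(\alpha_1,\dots,\alpha_m)\colon Z\to\Gm^m$ is finite and surjective. Pull back $\mathcal O(1)$, with its canonical metric, to the normalization of $\PP^m$ in the function field of $Z$. The result is ample and semipositive, and both the variety and the generic sequence $P_k$ have height zero. Yuan's equidistribution theorem \cite[Theorem 3.1]{Yu} then identifies $\nu$ with the normalized curvature measure. That measure is the pullback by $\psi$ of the Haar measure of $(S^1)^m$, divided by $\deg\psi$.

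Fix $(\alpha_2,\dots,\alpha_m)\in(S^1)^{m-1}$ outside a null set, and substitute $\alpha_1=e^{2\pi\sqrt{-1}s}$. After normalization we get a Riemann surface $S$, possibly disconnected, which is a finite branched cover of the $s$-plane. The preimage of $\R$ is a union of $\deg\psi$ continuous sections $P(s)$, disjoint outside a discrete set. By Fubini's theorem we may assume that almost every $P(s)$ lies in $Z^\circ$ over $\mathcal H$, and satisfies Lemma~\ref{lem:persist} if it is non-unitary. It suffices to show that each function $e(P(s))$ has upper mean at most $\chi/2$ on $\R$.

Take such a non-unitary point $P(s_0)$, and let $b\geq0$ be its value of $b(\rho)$. Continue its adapted logarithm over the part of its component of $S$ that maps to $Z^\circ$. The eigenvalues are real affine functions of $s$. So are their differences $\beta_i(s)$, and $\beta_1$ has slope $\pm2$.

A line subsheaf with $b(L)=b$ exists throughout, by Lemma~\ref{lem:persist} and continuation. At $s_0$ it is the maximal destabilizing subbundle, and it is not an eigenline at the elliptic punctures. Both properties then hold outside a countable set. By \eqref{eq:pardeg}, for almost all real $s$ there is a subbundle with
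\[2\pardeg L=\ell(s):=\chi-b-\sum_i|\beta_i(s)|.\]
Where $\ell(s)>0$, it must be the Hodge line. Thus $e(P(s))=\ell(s)$ almost everywhere on $I=\{\ell>0\}$. The set $I$ is an interval containing $s_0$, of length at most $\chi$, and $\ell$ vanishes at its ends $s_\pm$.

For an affine function $\beta$, the mean of $|\beta|$ on $I$ is at least $\frac14(|\beta(s_-)|+|\beta(s_+)|)$. Since $\sum_i|\beta_i(s_\pm)|=\chi-b$, the mean of $\ell$ on $I$ is at most $(\chi-b)/2\le\chi/2$.

Two intervals obtained in this way are equal or disjoint, because their functions $\ell$ agree on the overlap and vanish at their respective ends. These intervals cover $\{e(P(s))>0\}$ up to a null set, and their lengths are bounded. Hence $\int e\,d\nu\le\chi/2$.

\medskip
By \eqref{eq:limit}, every sequence of distinct motivic representations has a subsequence with $\lim\kappa\le\frac12$. This proves Theorem~\ref{thm:main}(1), and Case 1 proves (2). For (3), pull back the representations of Theorem~\ref{thm:YZ}. An \'etale pullback preserves $\kappa$, and restriction to a subgroup of finite index is finite-to-one on characters.\qed

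\subsection{\bf Curves of small Euler characteristic.}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
On an \'etale double cover, the pullbacks from Theorem~\ref{thm:YZ} have eigenvalue $-1$ at either zero or two punctures. A quadratic twist makes them unipotent everywhere, so $\Mot_1(X)$ is infinite.

Conversely, suppose $\Mot_1(X)$ is infinite and $X$ is not such a cover. Form $Z$ and $\nu$ as above. For nilpotent logarithms we have $\deg E(\rho,R)=0$, so $b(\rho)\equiv\chi\pmod2$. As $b(\rho)<\chi$, this gives $b(\rho)\le\chi-2$. Together with $\chi\le4$, this contradicts \eqref{eq:key} unless $\nu$ is carried by unitary characters.

By Thom's theorem \cite{Th}, there is a nontrivial word $W$ in two letters with $|\tr W-2|\le\frac12$ on $\mathrm{SU}(2)^2$. The variety $Z$ contains a Zariski dense representation into $\SL_2(\R)$. Choose loops $\gamma,\gamma'$ whose images under it freely generate a Schottky group. Then $F=\tr\rho(W(\gamma,\gamma'))-2$ is not identically zero on $Z$, but $\int\log|F|\,d\nu\le-\log2$. This contradicts \eqref{eq:norm}.
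\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:six}]
For $n\le6$, condition (2) says exactly that $X$ is a finite \'etale cover of a four-punctured line. So (2) implies (1) by pullback. For $n=3$, the local traces determine the character, and (1) fails.

Suppose that $n\in\{5,6\}$, that (1) holds, and that (2) fails. Form $Z$ and $\nu$ from the representations in (1). By \eqref{eq:key} and $b(\rho)<n-2$, almost every non-unitary point has $b(\rho)=n-3$. After reversing orientation, this says that the relative Euler class is $n-1$. Deroin and Tholozan \cite{DT} show that such representations send every simple loop to a non-hyperbolic element. Therefore $|\tr\rho(\gamma)|\le2$ almost everywhere, for each simple loop $\gamma$. It follows that the Weil heights of the eigenvalues of $\rho_k(\gamma)$ tend to zero.

Choose finitely many simple loops whose traces generate the trace ring, for instance the increasing products of the $\gamma_i$. Let $\mu_k\in\Gm^d$ be a tuple of their eigenvalues under $\rho_k$. Pass to a subsequence that is generic in an irreducible variety $V$ over $\overline\Q$, of positive dimension. By Zhang's theorem \cite{Zh}, an irreducible subvariety of a torus with a generic sequence of heights tending to zero is a torsion translate of a subtorus. So $V$ is such a translate.

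Add an eigenvalue of any further simple loop as a new coordinate. The same theorem gives a torsion translate that is finite and surjective over $V$. Hence, at a torsion point of $V$, every simple loop has eigenvalues that are roots of unity. The mapping class group orbit of the corresponding character has coordinates of the form $\zeta+\zeta^{-1}$, with $\zeta$ a root of unity, inside a fixed number field. So this orbit is finite.

Zariski density and non-scalar local monodromy are open conditions, and the local traces are constant on $V$. We have therefore found infinitely many Zariski dense characters with finite orbit and the same non-scalar local conjugacy classes. For $n\ge5$ there are only finitely many such characters, by the classification conjectured by Tykhyy and completed in \cite[Theorem C]{BM}, which builds on \cite{LT,LLL}. This contradiction finishes the proof.
\end{proof}

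\begin{thebibliography}{KNPS}

\bibitem[BP]{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[BM]{BM} S. Bronstein and A. Maret, \emph{Tykhyy's conjecture on finite mapping class group orbits}, arXiv:2409.04379.

\bibitem[CS]{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem[CuS]{CuS} M. Culler and P. Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. 117 (1983).

\bibitem[De]{De} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, 1987.

\bibitem[DT]{DT} B. Deroin and N. Tholozan, \emph{Supra-maximal representations from fundamental groups of punctured spheres to $\mathrm{PSL}(2,\R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

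\bibitem[Du]{Du} D. Dumas, \emph{Holonomy limits of complex projective structures}, Adv. Math. 315 (2017).

\bibitem[Fa]{Fa} G. Faltings, \emph{Arakelov's theorem for abelian varieties}, Invent. Math. 73 (1983).

\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).

\bibitem[Lam]{Lam} Y. H. J. Lam, \emph{Motivic local systems on curves and Maeda's conjecture}, arXiv:2211.06120.

\bibitem[LLL]{LLL} Y. H. J. Lam, A. Landesman and D. Litt, \emph{Finite braid group orbits on $\SL_2$-character varieties}, arXiv:2308.01376.

\bibitem[LL]{LL} Y. H. J. Lam and D. Litt, \emph{Geometric local systems on the projective line minus four points}, arXiv:2305.11314.

\bibitem[La]{La} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

\bibitem[LT]{LT} O. Lisovyy and Y. Tykhyy, \emph{Algebraic solutions of the sixth Painlev\'e equation}, J. Geom. Phys. 85 (2014).

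\bibitem[Ni]{Ni} N. Nitsure, \emph{Moduli space of semistable pairs on a curve}, Proc. London Math. Soc. 62 (1991).

\bibitem[Sc]{Sc} G. W. Schwarz, \emph{The topology of algebraic quotients}, in Topological methods in algebraic transformation groups, Progr. Math. 80, 1989.

\bibitem[Si1]{Si1} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

\bibitem[Si2]{Si2} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, in Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. 62, Part 2, 1997.

\bibitem[Th]{Th} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013).

\bibitem[VZ]{VZ} E. Viehweg and K. Zuo, \emph{A characterization of certain Shimura curves in the moduli stack of abelian varieties}, J. Differential Geom. 66 (2004).

\bibitem[YZ1]{YZ1} J. Yang and K. Zuo, \emph{Constructing algebraic solutions of Painlev\'e VI equation from $p$-adic Hodge theory and Langlands correspondence}, arXiv:2301.10054.

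\bibitem[YZ2]{YZ2} J. Yang and K. Zuo, \emph{Constructing families of abelian varieties of $\GL_2$-type over $4$-punctured complex projective line via $p$-adic Hodge theory and Langlands correspondence and application to algebraic solutions of Painlev\'e VI equation}, arXiv:2303.09298.

\bibitem[Yu]{Yu} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[Zh]{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
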